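\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\M}{\operatorname{M}}
\newcommand{\cbM}{\operatorname{cbM}}
\newcommand{\cbMS}{\operatorname{cbMS}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sP}{\mathscr{P}}
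\newcommand{\bE}{\mathbb{E}}

\title[On a theorem of K.~de~Leeuw]{On a theorem of K.~de~Leeuw\\ on restrictions of Fourier multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{43A22, 46L52 (primary), 22D25, 22E40, 43A07 (secondary)}
\keywords{non-commutative $L^p$ spaces, Fourier multipliers, Schur multipliers, lattices, amenability}

\begin{document}

\begin{abstract}
K.~de~Leeuw proved that continuous symbols of $L^p$ Fourier multipliers on $\mathbf{R}^d$ restrict to symbols on subgroups. We determine when this remains true for a subgroup $\Gamma$, given the discrete topology, of a connected Lie group: for $1<p<\infty$ and $p\neq 2$, it does exactly when the closure of $\Gamma$ is \emph{amenable}. In particular, the restriction theorem fails for $\SL_n(\mathbf{Z})\subset\SL_n(\mathbf{R})$ for every $n\geq 2$, and the compactification theorem fails for every non-amenable connected Lie group. The cause is an extension theorem: for a finitely supported function on a discrete subgroup, the infimum of the completely bounded Fourier multiplier norms of its extensions to the Lie group is its completely bounded \emph{Schur} multiplier norm. We also show that completely bounded symbols cannot always be pulled back by quotient homomorphisms.
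\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1965, K.~de~Leeuw \cite{deLeeuw} showed that a continuous symbol of an $L^p$ Fourier multiplier on $\mathbf{R}^d$ is still a symbol, with no increase of norm, when it is restricted to $\mathbf{Z}^d$ (the restriction theorem) or when $\mathbf{R}^d$ is given the discrete topology (the compactification theorem). Through the work of S.~Saeki \cite{Saeki} and N.~Lohou\'e \cite{Lohoue}, both statements became instances of a pullback theorem valid for all continuous homomorphisms of abelian locally compact groups.

On a non-abelian group $G$, Fourier multipliers act on the non-commutative spaces $L^p(\widehat G)$ of the group von~Neumann algebra $\sL(G)$. We write $\M^p(G)$ and $\cbM^p(G)$ for the spaces of symbols of bounded and of completely bounded multipliers (see Section~\ref{section:notations}). Let $\Gamma$ be a subgroup of $G$, not necessarily closed; in expressions such as $\M^p(\Gamma)$ it will always carry the discrete topology. We shall say that \emph{the conclusion of de~Leeuw's theorem holds for $(G,\Gamma,p)$} if $m|_\Gamma\in\M^p(\Gamma)$ for every continuous $m\in\M^p(G)$. This covers restriction, when $\Gamma$ is discrete in $G$, and compactification, when $\Gamma=G$. The first non-abelian results include the following.

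\begin{theorem}[M.~Caspers, J.~Parcet, M.~Perrin, \'E.~Ricard {\cite[th.~A and th.~D]{CPPR}}]
Let $G$ be a unimodular locally compact group and let $\Gamma$ be either a discrete subgroup of $G$ or the whole of $G$. If $\Gamma$ is amenable as a discrete group, then for every $p\in[1,\infty]$ and every continuous $m\in\M^p(G)$,
\[
\norm{m|_\Gamma}_{\M^p(\Gamma)}\leq\norm{m}_{\M^p(G)}.
\]
\end{theorem}

The restriction theorem of \cite{CPPR} applies more generally when $G$ has small neighbourhoods of the identity which are almost invariant under conjugation by $\Gamma$. Without such neighbourhoods, M.~Caspers, B.~Janssens, A.~Krishnaswamy-Usha and L.~Miaskiwskyi \cite{CJKM} obtained a local inequality, with a constant depending on the support of $m|_\Gamma$. This constant was further estimated by B.~Janssens and B.~Oudejans \cite{JO}. These works leave open the global problem for lattices in semisimple groups, such as $\SL_n(\mathbf{Z})\subset\SL_n(\mathbf{R})$. There the conclusion is obvious for $p=2$, and it follows from C.~Herz's restriction theorem \cite{Herz} for $p=1$ and $p=\infty$.

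The corresponding question for pushforwards was recently settled by P.~Poissel \cite{Poissel}, who showed that a theorem of M.~Jodeit~Jr.\ extends precisely to the open homomorphisms. Our main result is a characterisation of the same kind for de~Leeuw's theorem.

\begin{theorem}\label{theorem:main}
Let $G$ be a connected Lie group, let $\Gamma$ be a subgroup of $G$ and let $p\in\mathopen]1,\infty\mathclose[$, $p\neq 2$. For the conclusion of de~Leeuw's theorem to hold for $(G,\Gamma,p)$, it is necessary and sufficient that the closure $\overline\Gamma$ of $\Gamma$ in $G$ is amenable. More precisely:
\begin{enumerate}
\item If $\overline\Gamma$ is amenable, then for every bounded continuous function $m$ on $G$,
\[
\norm{m|_\Gamma}_{\M^p(\Gamma)}\leq\norm{m}_{\M^p(G)}
\qquad\text{and}\qquad
\norm{m|_\Gamma}_{\cbM^p(\Gamma)}\leq\norm{m}_{\cbM^p(G)}.
\]
\item If $\overline\Gamma$ is not amenable, there exists a smooth function $m$ on $G$, vanishing at infinity, such that $m\in\cbM^q(G)$ for every $q\in\mathopen]1,\infty\mathclose[$ and $m|_\Gamma\notin\M^q(\Gamma)$ for every $q\neq 2$.
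\end{enumerate}
\end{theorem}

\begin{corollary}
Let $p\in\mathopen]1,\infty\mathclose[$, $p\neq 2$. The restriction theorem fails for every lattice in a non-amenable connected Lie group, and in particular for $\SL_n(\mathbf{Z})\subset\SL_n(\mathbf{R})$, $n\geq 2$. For a connected Lie group $G$, the conclusion of de~Leeuw's theorem holds for $(G,G,p)$ if and only if $G$ is amenable.
\end{corollary}

Part (ii) comes from an exact computation of the norm which restriction induces on a discrete subgroup. If $\phi$ is a function on $\Gamma$, we let $\tilde\phi(s,t)=\phi(st^{-1})$ and we denote by $\norm{\tilde\phi}_{\cbMS^p(\Gamma)}$ the completely bounded norm of the Schur multiplier with symbol $\tilde\phi$ on the Schatten $p$-class of $\ell^2(\Gamma)$. We call a locally compact group $G$ \emph{admissible} if $\sL(G)$ is injective and $G$ has a closed amenable cocompact subgroup. Connected Lie groups and reductive $\ell$-adic groups are admissible.

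\begin{theorem}\label{theorem:extension}
Let $G$ be an admissible locally compact group, let $\Gamma$ be a discrete subgroup of $G$ and let $p\in\mathopen]1,\infty\mathclose[$. For every finitely supported function $\phi$ on $\Gamma$,
\[
\inf\bigl\{\norm{m}_{\cbM^p(G)}\bigm| m\text{ continuous and }m|_\Gamma=\phi\bigr\}=\norm{\tilde\phi}_{\cbMS^p(\Gamma)}.
\]
The infimum is unchanged if one only allows the functions
\begin{equation}\label{eq:mu}
m_u(g)=\sum_{\gamma\in\Gamma}\phi(\gamma)\,u(g\gamma^{-1}),
\end{equation}
where $u$ is smooth, positive definite, equal to $1$ at the identity and compactly supported in a prescribed neighbourhood of the identity.
\end{theorem}

The inequality $\geq$ is known. It combines the transference from Fourier to Schur multipliers (\cite[th.~4.2]{CS}, \cite[th.~4.1]{Vos}) with the restriction theorem for continuous symbols of Schur multipliers \cite[th.~1.19]{LS}. The inequality $\leq$ is new. Extensions of the form \eqref{eq:mu} go back to M.~Jodeit~Jr.\ \cite{Jodeit}; see \cite[appendix~B]{CPPR} for earlier non-abelian versions.

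Theorem~\ref{theorem:extension} shows that a restriction theorem would force Schur multipliers to control Fourier multipliers on $\Gamma$. A.~Gonz\'alez-P\'erez, J.~Parcet, J.~P\'erez Garc\'ia and S.~Wang \cite{GPPW} have recently proved that this is false on free groups, and we use their example. They also proved that it is false on $\operatorname{PSL}_2(\mathbf{R})$, so it would not be enough to extend $\phi$ as a Schur multiplier and then apply a general transference principle on $G$.

Our proof takes place in an ultrapower of $L^p(\widehat G)$. The elements whose frequencies are concentrated at the identity are described by a von~Neumann algebra $\sA$, on which $\Gamma$ acts by conjugation (Section~\ref{section:ultrapowers}). The main observation is that the injectivity of $\sL(G)$ makes this action \emph{amenable}, although the action of $\Gamma$ on $\sL(G)$ is inner. This allows a transference argument (Section~\ref{section:extension}). In Section~\ref{section:restrictions}, we prove Theorem~\ref{theorem:main} and show that amenability cannot be removed from the completely bounded pullback theorem for open homomorphisms of \cite[\S\,4.2]{Poissel}. We do not treat restrictions to non-discrete closed subgroups with their own topology, nor the converse of the compactification inequality.

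\section{Terminology and notations}\label{section:notations}

\subsection{Groups}
Locally compact groups are assumed second countable, except for subgroups given the discrete topology. We write $e_G$, $\Delta_G$ and $\lambda$ for the identity element, the modular function and the left regular representation of $G$. Integrals are taken against a left Haar measure, and $p'$ is the exponent conjugate to $p$. The space $\sD(G)$ of compactly supported smooth functions is understood in the sense of F.~Bruhat \cite{Bruhat}; it is dense in the Fourier algebra $A(G)$ \cite{Eymard}. We let
\[
\sP=\{u\in\sD(G)\mid u\text{ is positive definite and }u(e_G)=1\}.
\]
This set is convex and stable under products and inner automorphisms. It contains the coefficients $\langle\lambda(\cdot)\xi|\xi\rangle$ of the unit vectors $\xi\in\sD(G)$. Hence it contains functions with arbitrarily small supports, and its span is dense in $A(G)$.

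If $G$ is a connected Lie group, $\sL(G)$ is injective by a theorem of A.~Connes \cite[\S\,6]{Connes}. The preimage of a minimal parabolic subgroup of the adjoint group of $G/\operatorname{Rad}G$ is amenable and cocompact, so $G$ is admissible. Reductive $\ell$-adic groups are of type~I \cite{Bernstein} and are admissible for the same reason.

Let $P$ be a closed amenable cocompact subgroup of $G$, and let $G$ act on the space $\sC(G/P)$ of continuous functions by $(s\cdot f)(gP)=f(s^{-1}gP)$. Every discrete subgroup $\Gamma$ acts amenably on $G/P$ \cite[th.~5.4.1]{BO}. This means that for every finite set $Q\subset\Gamma$ and every $\varepsilon>0$, there are non-negative functions $f_t\in\sC(G/P)$, $t\in\Gamma$, which are zero for $t$ outside a finite set $S$, such that
\begin{equation}\label{eq:amenable}
\sum_{t\in\Gamma}f_t=1\qquad\text{and}\qquad\sum_{t\in\Gamma}\lvert f_{\gamma t}-\gamma\cdot f_t\rvert\leq\varepsilon\quad\text{for every }\gamma\in Q.
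\end{equation}
After mixing with the uniform probability on $S$, we may suppose that $f_t>0$ everywhere when $t\in S$.

\subsection{Non-commutative \texorpdfstring{$L^p$}{Lp} spaces}
If $\sM$ is a von~Neumann algebra, $L^p(\sM)$ is its Haagerup $L^p$ space and $\tr$ is the canonical functional on $L^1(\sM)$ \cite{PXsurvey}. Transposes refer to the pairing $\tr(xy)$. We write $\Mat_S(\sM)$ for the algebra of matrices over $\sM$ indexed by a finite set $S$. We shall use the following results, in which $1<p<\infty$.

\begin{itemize}
\item[(L1)] $L^p(\sM)$ is uniformly convex and uniformly smooth \cite{PXsurvey}. If $y=v\lvert y\rvert$ is a polar decomposition, then $J(y)=\lvert y\rvert^{p-1}v^*$ is, up to normalisation, the only norming functional of $y$. Hence the transpose of a contraction which fixes $y$ fixes $J(y)$.

\item[(L2)] Let $k\in L^p(\sM)$ be positive with support $e$. The map $a\mapsto k^{1/2}ak^{1/2}$ is an injection of $e\sM e$ onto a dense subspace of $eL^p(\sM)e=L^p(e\sM e)$, and it maps the order interval $[0,e]$ onto $[0,k]$ (see \cite{JRX,AR}).

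\item[(L3)] Let $\bE$ be a conditional expectation from $\sM$ onto a von~Neumann subalgebra $\sA$, preserving a faithful normal positive functional with density $h$. For $1\leq r\leq\infty$, $L^r(\sA)$ is a subspace of $L^r(\sM)$ containing $h^{1/r}$, and $\bE$ induces a contractive projection $\bE_r$ onto it. One has $\tr\circ\bE_1=\tr$ and, whenever the exponents match, $\bE_r(axb)=a\,\bE_q(x)\,b$ for $x\in L^q(\sM)$ and $a,b$ in $L^p$ spaces of $\sA$ \cite[\S\,2]{JX}.

\item[(L4)] (H.~Kosaki \cite{Kosaki}.) If $h\in L^1(\sM)$ is positive with support $1$, then $x\mapsto xh^{1/p'}$ is an isometry of $L^p(\sM)$ onto the complex interpolation space $[\sM h,L^1(\sM)]_{1/p}$, where $\sM h$ carries the norm of $\sM$.

\item[(L5)] (Y.~Raynaud \cite{Raynaud}.) For every ultrafilter $\mathfrak U$, there is a von~Neumann algebra $\sN$, containing $\sM$ as a unital C*-subalgebra, such that the ultrapower $L^p(\sM)_{\mathfrak U}$ is isometric to $L^p(\sN)$. The identification preserves positive cones, adjoints and $\sM$-bimodule structures, and is compatible with matrix amplifications.
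\end{itemize}

\subsection{Fourier and Schur multipliers}
As in \cite[\S\,3]{Poissel}, $L^p(\widehat G)$ is the Fourier transform of the interpolation space $[A'(G),A(G)]_{1/p}$. It is isometric to $L^p(\sL(G))$. For $p\geq 2$, this isometry sends the Fourier transform $\hat f$ of a bounded compactly supported function to $\lambda(f)D^{1/p}$, where $D$ is the density of the Plancherel weight \cite{Caspers,CS}. One has $D^{it}\lambda(s)D^{-it}=\Delta_G(s)^{it}\lambda(s)$. A reader only interested in unimodular groups may take $D=1$.

A function $m\in L^\infty(G)$ belongs to $\M^p(G)$ if the map $\hat f\mapsto\widehat{mf}$, $f\in\sD(G)$, extends to a bounded operator $T_m$ on $L^p(\widehat G)$. It belongs to $\cbM^p(G)$ if $\operatorname{id}\otimes T_m$ is bounded on $L^p(B(\ell^2)\mathbin{\overline\otimes}\sL(G))$. Both spaces are Banach spaces for the corresponding operator norms. We keep writing $T_m$ for $\operatorname{id}\otimes T_m$ and $\lambda(s)$ for $1\otimes\lambda(s)$. For a function $\psi$ on $\Gamma\times\Gamma$, $\norm{\psi}_{\cbMS^p(\Gamma)}$ is the supremum, over the finite sets $S\subset\Gamma$ and the integers $n$, of the norm of $(x_{st})\mapsto(\psi(s,t)x_{st})$ on $L^p(\Mat_S(\Mat_n(\mathbf{C})))$.

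The following properties are standard (see \cite{CS}, \cite[\S\,5]{HJX} and \cite[\S\,3]{Poissel}).
\begin{itemize}
\item[(M1)] The three multiplier norms are unchanged when $p$ is replaced with $p'$. They are non-decreasing in $p\geq 2$ and equal the uniform norm for $p=2$.
\item[(M2)] $A(G)$ is contractively contained in $\cbM^p(G)$. If $u\in\sP$, then $T_u$ is a completely positive complete contraction.
\item[(M3)] $T_m(\lambda(s)x\lambda(t))=\lambda(s)\,T_{m(s\,\cdot\,t)}(x)\,\lambda(t)$. In particular, translations preserve the norms of symbols.
\end{itemize}
In view of (M1), \emph{we suppose from now on that $2\leq p<\infty$}.

\section{Fourier multipliers on ultrapowers}\label{section:ultrapowers}

In this section, $G$ is any locally compact group and $\sM$ is either $\sL(G)$ or $B(\ell^2)\mathbin{\overline\otimes}\sL(G)$. We fix an ultrafilter $\mathfrak U$ and write $L^p(\sM)_{\mathfrak U}=L^p(\sN)$. A bounded operator on $L^p(\sM)$ induces an operator of the same norm on $L^p(\sN)$, which we denote by the same letter.

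\subsection{Elements concentrated at the identity}
Let
\[
Z=\{y\in L^p(\sN)\mid T_uy=y\text{ for every }u\in\sP\}.
\]
We direct the commutative semigroup $\sP$ by divisibility.

\begin{lemma}\label{lemma:ergodic}
The net $(T_u)_{u\in\sP}$ converges strongly on $L^p(\sN)$ to a completely positive contractive projection $E$ onto $Z$. For $x\in L^p(\sN)$, $y\in Z$ and $s\in G$:
\begin{enumerate}
\item $T_v(y\lambda(s))=v(s)\,y\lambda(s)$ for every $v\in A(G)$;
\item $E(y\lambda(s))=0$ if $s\neq e_G$;
\item $E(\lambda(s)x\lambda(s)^*)=\lambda(s)E(x)\lambda(s)^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
The convergence is the mean ergodic theorem. The set $\{T_ux\mid u\in\sP\}$ is convex and stable under the contractions $T_v$, $v\in\sP$. Its closure has a unique element $E(x)$ of least norm, which therefore lies in $Z$. Since $\norm{T_{uv}x-E(x)}\leq\norm{T_ux-E(x)}$, the net $(T_ux)$ converges to $E(x)$. The limit $E$ is linear, contractive, completely positive and equal to the identity on $Z$.

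The relation $T_vy=v(e_G)y$ holds for $v\in\sP$, hence for every $v\in A(G)$ by (M2). Together with (M3), this gives (i). Then (ii) holds because $u(s)=0$ for all large enough $u\in\sP$. Finally, (iii) follows from (M3), conjugation by $s$ being an automorphism of the directed set $\sP$.
\end{proof}

For $s\in G$, we define a contraction $E_s$ of $L^p(\sN)$ by
\begin{equation}\label{eq:Es}
E_s(x)=E(x\lambda(s)^*)\lambda(s)=\lim_{u\in\sP}T_{u(\cdot\,s^{-1})}(x).
\end{equation}
The second equality follows from (M3).

\subsection{The associated conditional expectation}
The next lemma realises $E$ as a conditional expectation on a large enough corner of $\sN$. The construction of $\bE$ is that of C.~Arhancet and Y.~Raynaud \cite{AR}, which builds on \cite{JRX}. We repeat it since it is short.

\begin{lemma}\label{lemma:expectation}
Let $\Gamma$ be a countable subgroup of $G$ and let $x\in L^p(\sN)$ be such that the elements $E_s(x)$, $s\in\Gamma$, are not all zero. There exists a non-zero positive $k\in Z$ whose support $e$ commutes with $\lambda(\Gamma)$ and has the following properties, where $\sB=e\sN e$ and $w_s=\lambda(s)e$.
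\begin{enumerate}
\item There is a normal conditional expectation $\bE$ from $\sB$ onto a von~Neumann subalgebra $\sA$, preserving $\tr(k^p\,\cdot\,)$, such that $E=\bE_p$ on $L^p(\sB)$.
\item For $s\in\Gamma$ and $a\in\sB$, $\bE(w_saw_s^*)=w_s\bE(a)w_s^*$. If $s\neq e_G$, then $\bE(w_s)=0$.
\item $E_s(x)=E_s(exe)$ for every $s\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $E$ is positive, each $E(x\lambda(s)^*)$, $s\in\Gamma$, is a linear combination of four positive elements of $Z$. These elements and their conjugates by $\lambda(\Gamma)$ form a countable subset of $Z$. Let $k$ be their sum with strictly positive, sufficiently small weights. Its support $e$ is the supremum of their supports. Hence $e$ commutes with $\lambda(\Gamma)$, and $E(x\lambda(s)^*)\in L^p(\sB)$ for every $s\in\Gamma$.

(i) If $0\leq a\leq e$, then $0\leq E(k^{1/2}ak^{1/2})\leq k$. By (L2), there is a unique linear map $\bE$ on $\sB$ such that
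\begin{equation}\label{eq:lift}
E(k^{1/2}ak^{1/2})=k^{1/2}\bE(a)k^{1/2}.
\end{equation}
It is unital and idempotent, and the same argument applied to matrices shows that it is completely positive. Let $\nu(a)=\tr(k^pa)$. By (L1), ${}^tE$ fixes $k^{p-1}$, so pairing \eqref{eq:lift} with $k^{p-1}$ gives $\nu\circ\bE=\nu$. Since $\nu$ is faithful and normal on $\sB$, $\bE$ is normal.

If $a=\bE(a)$, then $\bE(a^*a)-a^*a$ is positive and annihilated by $\nu$, hence zero. The range $\sA$ of $\bE$ is therefore a von~Neumann subalgebra, and $\bE$ is a conditional expectation. By (L3), $\bE_p$ also satisfies \eqref{eq:lift}. By density, it coincides with $E$ on $L^p(\sB)$.

(ii) We now have $L^p(\sA)=Z\cap L^p(\sB)$, and $E(ya)=y\bE(a)$ for $y\in L^p(\sA)$ and $a\in\sB$. As $w_s^*kw_s\in L^p(\sA)$, Lemma~\ref{lemma:ergodic} gives
\[
k\,\bE(w_saw_s^*)=E(kw_saw_s^*)=w_sE(w_s^*kw_sa)w_s^*=k\,w_s\bE(a)w_s^*.
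\]
It also gives $k\,\bE(w_s)=E(k\lambda(s))=0$ for $s\neq e_G$. We may cancel $k$, whose support is $e$.

(iii) Let $x_s=x\lambda(s)^*$ and $y=E(x_s-ex_se)$. By the choice of $e$ and by (i), $y\in Z\cap L^p(\sB)$. So $J(y)=eJ(y)e$ is fixed by ${}^tE$, and
\[
\norm{y}_p^p=\tr(J(y)y)=\tr\bigl(J(y)(x_s-ex_se)\bigr)=0.\qedhere
\]
\end{proof}

\section{The extension theorem}\label{section:extension}

Throughout this section, $G$ is admissible, $P$ is a closed amenable cocompact subgroup, $\Gamma$ is a discrete subgroup and $\phi$ is a finitely supported function on $\Gamma$. We take $\sM=B(\ell^2)\mathbin{\overline\otimes}\sL(G)$. We fix a neighbourhood $V$ of $e_G$ such that $V\cap\Gamma=\{e_G\}$, and we denote by $\sP_V$ the set of the elements of $\sP$ supported in $V$. This set is convex and contains all large enough elements of $\sP$. For $u\in\sP_V$, the function $m_u$ of \eqref{eq:mu} belongs to $\sD(G)$ and extends $\phi$. We let
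\[
c=\inf_{u\in\sP_V}\norm{m_u}_{\cbM^p(G)}.
\]
To prove Theorem~\ref{theorem:extension}, we must show that $c\leq\norm{\tilde\phi}_{\cbMS^p(\Gamma)}$.

\subsection{Reduction to an estimate in an ultrapower}
A minimax argument provides a single vector which tests all the extensions at once.

\begin{lemma}\label{lemma:minimax}
There exist an ultrafilter $\mathfrak U$ and an element $x$ of the unit ball of $L^p(\sM)_{\mathfrak U}$ such that
\[
\Bigl\lVert\sum_{\gamma\in\Gamma}\phi(\gamma)E_\gamma(x)\Bigr\rVert_p\geq c.
\]
\end{lemma}

\begin{proof}
Let $I$ be a non-empty finite subset of $\sP_V$ and let $n\geq 1$. Consider the set $K\subset\mathbf{R}^I$ of the vectors
\[
\bigl(\Re\tr(y\,T_{m_u}x)\bigr)_{u\in I},
\]
where $x$ and $y$ range over the unit balls of $L^p(\sM)$ and $L^{p'}(\sM)$. This set is convex. Indeed, let $v_0,v_1\in B(\ell^2)$ be isometries with orthogonal ranges. The convex combination with weights $t_0,t_1$ of the vectors given by $(x_0,y_0)$ and $(x_1,y_1)$ is the vector given by
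\[
x=\sum_it_i^{1/p}v_ix_iv_i^*\qquad\text{and}\qquad y=\sum_it_i^{1/p'}v_iy_iv_i^*.
\]

Suppose that $K$ does not meet $\mathopen]c-1/n,\infty\mathclose[^I$. By the Hahn--Banach theorem, there is a probability vector $(t_u)_{u\in I}$ such that $\sum_ut_u\kappa_u\leq c-1/n$ for every $\kappa\in K$. Then $v=\sum_ut_uu$ belongs to $\sP_V$ and $\norm{m_v}_{\cbM^p(G)}\leq c-1/n$, a contradiction. So there is an $x_{I,n}$ in the unit ball of $L^p(\sM)$ such that $\norm{T_{m_u}x_{I,n}}_p>c-1/n$ for every $u\in I$.

Let $\mathfrak U$ be an ultrafilter finer than the filter of sections of the directed set of pairs $(I,n)$, and let $x$ be the class of $(x_{I,n})$. Then $\norm{T_{m_u}x}_p\geq c$ for every $u\in\sP_V$. We conclude by \eqref{eq:Es}.
\end{proof}

We may suppose that $c>0$. We fix such an ultrafilter and such an $x$, together with the objects $k$, $e$, $\sB$, $\sA$, $\bE$ and $w_s$ given by Lemma~\ref{lemma:expectation}.

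\subsection{An equivariant map into the centre}
The following lemma is the main step. Its starting point is to restrict to $L^\infty(G)$ a conditional expectation onto $\sL(G)$, a device familiar from the work of A.~Lau and A.~Paterson on inner amenability \cite{LP}.

\begin{lemma}\label{lemma:centre}
There exists a unital positive linear map $\Theta$ from $\sC(G/P)$ to the centre of $\sA$ such that $\Theta(s\cdot f)=w_s\Theta(f)w_s^*$ for every $s\in\Gamma$ and every $f\in\sC(G/P)$.
\end{lemma}

\begin{proof}
Since $\sL(G)$ is injective, there is a conditional expectation $\Phi$, in general not normal, from $B(L^2(G))$ onto $\sL(G)$. Let $\sigma_t$ be the conjugation by the multiplication operator $\Delta_G^{it}$. It fixes $L^\infty(G)$ pointwise and restricts on $\sL(G)$ to the modular group of the Plancherel weight. Averaging $\sigma_t\circ\Phi\circ\sigma_{-t}$ against an invariant mean on the discrete group $\mathbf{R}$, we may suppose that $\Phi$ commutes with every $\sigma_t$.

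We view $\sC(G/P)$ as an algebra of multiplication operators on $L^2(G)$. For $f\in\sC(G/P)$, the element $\Phi(f)$ is fixed by the modular group and therefore commutes with $D$. As $\Phi$ is an $\sL(G)$-bimodule map, we also have
\begin{equation}\label{eq:equivariance}
\Phi(g\cdot f)=\lambda(g)\Phi(f)\lambda(g)^*\qquad\text{for every }g\in G.
\end{equation}

We claim that $\Phi(f)$ commutes with every $y\in Z$. The action of $G$ on $\sC(G/P)$ is norm continuous, so by density we may suppose that $f=\int_G\psi(t)\,t\cdot f_0\,dt$ with $\psi\in\sD(G)$ and $f_0\in\sC(G/P)$. Let $b=\Phi(f)$, $b_t=\Phi(t\cdot f_0)$ and $\psi_t(g)=\psi(g^{-1}t)$. By \eqref{eq:equivariance},
\[
\lambda(g)b=\int_G\psi_t(g)\,b_t\lambda(g)\,dt.
\]
Fix $u\in\sP$. For $\eta\in\sD(G)$, integrating this against $u(g)\eta(g)\,dg$ gives
\[
\lambda(u\eta)b=\int_Gb_t\,\lambda(u\psi_t\eta)\,dt.
\]
We multiply on the right by $D^{1/p}$, which commutes with $b$. By density, we obtain
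\begin{equation}\label{eq:commutation}
T_u(y)\,b=\int_Gb_t\,T_{u\psi_t}(y)\,dt\qquad\text{for every }y\in L^p(\sM).
\end{equation}
The map $t\mapsto b_t$ is norm continuous, and $t\mapsto u\psi_t$ is a compactly supported continuous map from $G$ to $A(G)$. By (M2), the integral in \eqref{eq:commutation} thus converges in the norm of operators on $L^p(\sM)$. Consequently, \eqref{eq:commutation} remains true in the ultrapower. For $y\in Z$, Lemma~\ref{lemma:ergodic}\,(i) turns it into
\[
yb=\int_G\psi(t)\,b_t\,y\,dt=by,
\]
which proves the claim.

Now let $f\in\sC(G/P)$ be arbitrary and let $b=\Phi(f)$. The elements $b$ and $b^*$ commute with $k$, hence with $e$. If $a\in\sA$, then $ak\in Z$, so $bak=akb=abk$. Cancelling $k$, we see that $be$ commutes with $\sA$. Therefore $\Theta(f)=\bE(\Phi(f)e)$ lies in the centre of $\sA$. The map $\Theta$ is unital and positive. It is equivariant by \eqref{eq:equivariance} and Lemma~\ref{lemma:expectation}\,(ii).
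\end{proof}

\subsection{Transference lemmas}
We first check that Schur multipliers act on matrices with entries in $L^p(\sA)$.

\begin{lemma}\label{lemma:coefficients}
For every finite set $S\subset\Gamma$, the entrywise multiplication by $\tilde\phi$ has norm at most $\norm{\tilde\phi}_{\cbMS^p(\Gamma)}$ on $L^p(\Mat_S(\sA))$.
\end{lemma}

\begin{proof}
Consider the same estimate with another algebra in place of $\sA$. It holds for finite-dimensional algebras by definition. It then holds, by density, for finite injective algebras with separable predual, since these are hyperfinite \cite{Connes}.

By U.~Haagerup's reduction theorem \cite[th.~2.1 and th.~3.1]{HJX}, $\sM$ is the range of a faithful normal conditional expectation on a crossed product $\mathscr R$ of $\sM$ by a countable abelian group. Moreover, $\mathscr R$ has an increasing sequence of finite subalgebras, ranges of faithful normal conditional expectations, whose $L^p$ spaces have dense union in $L^p(\mathscr R)$. All these algebras are injective because $\sM$ is. So the estimate holds for $\mathscr R$ and for $\sM$. It passes to $\sN$ by (L5), and $L^p(\Mat_S(\sA))$ is a subspace of $L^p(\Mat_S(\sN))$.
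\end{proof}

The next lemma is a version of the transference argument of S.~Neuwirth and \'E.~Ricard \cite{NR} in which F\o lner sets are replaced with central partitions of unity. For amenable trace-preserving actions, this idea is due to A.~Gonz\'alez-P\'erez \cite{GP}. Our algebra $\sA$ need not have a trace.

\begin{lemma}\label{lemma:transference}
Let $S$ be a finite subset of $\Gamma$. Let $(z_t)_{t\in\Gamma}$ be positive central elements of $\sA$ with sum $e$, invertible for $t\in S$ and zero for $t\notin S$. For $\gamma\in\Gamma$, let
\[
c_\gamma=\sum_{t\in\Gamma}z_{\gamma t}^{1/2}\,(w_\gamma z_tw_\gamma^*)^{1/2}.
\]
Then, for every $y\in L^p(\sB)$,
\[
\Bigl\lVert\sum_{\gamma\in\Gamma}\phi(\gamma)\,c_\gamma E_\gamma(y)\Bigr\rVert_p\leq\norm{\tilde\phi}_{\cbMS^p(\Gamma)}\norm{y}_p.
\]
\end{lemma}

\begin{proof}
Let $d_s=w_s^*z_sw_s$, which is central in $\sA$, and let $d\in\Mat_S(\sA)$ be the diagonal matrix with entries $d_s$. For $r\in[1,\infty]$, we define bounded maps from $L^r(\sB)$ to $L^r(\Mat_S(\sA))$ by
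\[
\Psi_r(y)=\bigl(\bE_r(w_s^*yw_t)\bigr)_{s,t\in S}\qquad\text{and}\qquad A_r(y)=d^{1/(2r)}\,\Psi_r(y)\,d^{1/(2r)}.
\]
By (L3), the transpose of $A_{r'}$ is the map from $L^r(\Mat_S(\sA))$ to $L^r(\sB)$ given by
\[
B_r(Y)=\sum_{s,t\in S}w_s\,d_s^{1/(2r')}\,Y_{st}\,d_t^{1/(2r')}\,w_t^*.
\]

We first show that every $A_r$ is a contraction. The completely positive map $A_\infty$ is unital because $\bE(w_s^*w_t)=0$ for $s\neq t$. The completely positive map $B_\infty$ is unital because $\sum_sz_s=e$. So $A_\infty$ and $A_1$ are contractions.

For the other exponents, let $h=k^p$ and let $\tilde h$ be the diagonal matrix with entries $w_t^*hw_t=(w_t^*kw_t)^p$. These entries are positive elements of $L^1(\sA)$ with support $e$, and $\tilde h$ commutes with $d$. Consider the operators
\[
U_\zeta=d^{\zeta/2}\,\Psi_1(\cdot)\,d^{\zeta/2},\qquad 0\leq\Re\zeta\leq 1.
\]
The module property of $\bE$ gives, for $y\in L^r(\sB)$,
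\[
U_\zeta(yh^{1/r'})=d^{\zeta/2}\,\Psi_r(y)\,d^{\zeta/2}\,\tilde h^{1/r'}.
\]
Since $d$ is invertible, $(U_\zeta)$ is a bounded analytic family of operators from the couple $(\sB h,L^1(\sB))$ to the couple $(\Mat_S(\sA)\tilde h,L^1(\Mat_S(\sA)))$. It is contractive between the first spaces when $\Re\zeta=0$, and between the second spaces when $\Re\zeta=1$. By interpolation and (L4), $A_r$ is a contraction for every $r$. Hence so is every $B_r$.

By Lemma~\ref{lemma:ergodic}\,(iii), $w_s\,\bE_p(w_s^*yw_t)\,w_t^*=E_{st^{-1}}(y)$ for $y\in L^p(\sB)$. Therefore
\[
B_p\bigl(\tilde\phi\cdot A_p(y)\bigr)=\sum_{s,t\in S}\phi(st^{-1})\,z_s^{1/2}E_{st^{-1}}(y)\,z_t^{1/2}.
\]
We have $E_\gamma(y)\in L^p(\sA)w_\gamma$, and the centre of $\sA$ commutes with $L^p(\sA)$. Hence
\[
E_\gamma(y)z_t^{1/2}=(w_\gamma z_tw_\gamma^*)^{1/2}E_\gamma(y).
\]
Setting $s=\gamma t$, we obtain $B_p(\tilde\phi\cdot A_p(y))=\sum_\gamma\phi(\gamma)c_\gamma E_\gamma(y)$. We conclude by Lemma~\ref{lemma:coefficients}.
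\end{proof}

\subsection{Proof of the extension theorem}

\begin{proof}[Proof of Theorem~\ref{theorem:extension}]
Let $\varepsilon>0$. Choose functions $f_t$ satisfying \eqref{eq:amenable}, with $Q$ the support of $\phi$, and strictly positive for $t\in S$. The elements $z_t=\Theta(f_t)$ satisfy the assumptions of Lemma~\ref{lemma:transference}.

Let $\gamma\in Q$ and write $z'_t=w_\gamma z_tw_\gamma^*=\Theta(\gamma\cdot f_t)$. Computing in the centre of $\sA$, we get
\[
0\leq e-c_\gamma=\frac12\sum_t\bigl(z_{\gamma t}^{1/2}-(z'_t)^{1/2}\bigr)^2\leq\frac12\sum_t\lvert z_{\gamma t}-z'_t\rvert
\leq\frac12\,\Theta\Bigl(\sum_t\lvert f_{\gamma t}-\gamma\cdot f_t\rvert\Bigr)\leq\frac\varepsilon2\,e.
\]
Lemmas~\ref{lemma:minimax}, \ref{lemma:expectation}\,(iii) and \ref{lemma:transference} then give
\[
c\leq\Bigl\lVert\sum_\gamma\phi(\gamma)E_\gamma(exe)\Bigr\rVert_p\leq\norm{\tilde\phi}_{\cbMS^p(\Gamma)}+\frac\varepsilon2\sum_\gamma\lvert\phi(\gamma)\rvert.
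\]
As $\varepsilon$ is arbitrary, $c\leq\norm{\tilde\phi}_{\cbMS^p(\Gamma)}$. The reverse inequality, for arbitrary continuous extensions, is the known one recalled after the statement of the theorem.
\end{proof}

\section{Restrictions and pullbacks of Fourier multipliers}\label{section:restrictions}

In this section, $2<p<\infty$.

\subsection{Subgroups with amenable closure}
Part (i) of Theorem~\ref{theorem:main} holds in every locally compact group. The proof follows the strategy of \cite{CPPR}, with interpolation in place of their estimates for almost multiplicative maps. The averaging in the next lemma is classical (\emph{cf.}\ \cite{LR}).

\begin{lemma}\label{lemma:central}
Let $G$ be a locally compact group and let $H$ be a closed amenable subgroup of $G$. Some ultrapower of $L^p(\widehat G)$ contains a unit vector $y\in Z$ which commutes with $\lambda(H)$.
\end{lemma}

\begin{proof}
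For $s\in G$ and $\zeta\in\mathbf{C}$, let $C_{s,\zeta}f=\Delta_G(s)^{1-\zeta}f(s^{-1}\cdot s)$. This is an isometry of $A'(G)$ when $\Re\zeta=0$ and of $A(G)$ when $\Re\zeta=1$. It thus acts isometrically on $L^r(\widehat G)$ when $\Re\zeta=1/r$. On $L^p(\widehat G)$, $C_{s,1/p}$ is the conjugation by $\lambda(s)$. Let $I\subset\sP$ and $Q\subset H$ be finite sets with $e_G\in Q$, and let $R_\zeta$ be the arithmetic mean of the operators $T_u$, $u\in I$, and $C_{s,\zeta}$, $s\in Q$.

We first show that $R_{1/2}$ has norm $1$ on $L^2(\widehat G)\simeq L^2(G)$. Let $\varepsilon>0$. By Reiter's property, there is a compactly supported probability density $\rho$ on $H$ such that $\norm{\rho(s^{-1}\cdot)-\rho}_1\leq\varepsilon^2$ for $s\in Q$. Let $f_0$ be a probability density on $G$ supported near $e_G$, and let
\[
f=\int_H\rho(t)\,C_{t,0}f_0\,dt,\qquad\xi=f^{1/2}.
\]
Then $\xi$ is a unit vector, and $\norm{C_{s,1/2}\xi-\xi}_2^2\leq\norm{C_{s,0}f-f}_1\leq\varepsilon^2$ for $s\in Q$. If the support of $f_0$ is small enough, we also have $\norm{u\xi-\xi}_2\leq\varepsilon$ for $u\in I$. Hence $\norm{R_{1/2}}=1$.

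Since $L^2(\widehat G)=[L^p(\widehat G),L^{p'}(\widehat G)]_{1/2}$, it follows from \cite[lemma~4.3.2]{BL} that
\[
0=\log\norm{R_{1/2}}_{L^2\to L^2}\leq\int\log\norm{R_\zeta}_{L^{1/\Re\zeta}\to L^{1/\Re\zeta}}\,d\omega(\zeta),
\]
where $\omega$ is the harmonic measure at $1/2$ of the strip $1/p\leq\Re\zeta\leq 1/p'$. The norms under the integral are at most $1$ and depend continuously on $\zeta$, so they all equal $1$. In particular, $R_{1/p}$ has norm $1$ on $L^p(\widehat G)$.

Now $R_{1/p}$ is a mean of contractions, one of which is the identity. By uniform convexity, there are unit vectors which are moved arbitrarily little by all these contractions. We take an ultralimit as $I$ and $Q$ increase and the error tends to $0$.
\end{proof}

\begin{proposition}\label{proposition:positive}
Let $G$ be a locally compact group and let $\Gamma$ be a subgroup of $G$ with amenable closure. For every continuous $m\in\M^p(G)$,
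\[
\norm{m|_\Gamma}_{\M^p(\Gamma)}\leq\norm{m}_{\M^p(G)}\qquad\text{and}\qquad\norm{m|_\Gamma}_{\cbM^p(\Gamma)}\leq\norm{m}_{\cbM^p(G)}.
\]
\end{proposition}

\begin{proof}
Convolving $m$ on the left with probability densities in $\sD(G)$ does not increase its norms and approximates it pointwise. We may therefore suppose that $m$ is smooth. Let $y$ be given by Lemma~\ref{lemma:central} for $H=\overline\Gamma$. Given $s\in\Gamma$, choose $v\in\sD(G)$ with $v(s)=1$. Lemma~\ref{lemma:ergodic}\,(i) gives
\begin{equation}\label{eq:eigen}
T_m(\lambda(s)y)=T_mT_v(\lambda(s)y)=T_{mv}(\lambda(s)y)=m(s)\lambda(s)y.
\end{equation}
The element $h=\lvert y^*\rvert^p=yJ(y)$ commutes with $\lambda(\Gamma)$. By (L1), for every $u\in\sP$,
\[
\tr(\lambda(s)h)=\tr\bigl(J(y)\,T_u(\lambda(s)y)\bigr)=u(s)\tr(\lambda(s)h).
\]
So $\tr(\lambda(s)h)=0$ for $s\in\Gamma\setminus\{e_G\}$.

Let $a=\sum_sa_s\otimes\lambda(s)$ be a finite sum over $\Gamma$ with $a_s\in\Mat_n(\mathbf{C})$, and let $a_\Gamma\in\Mat_n(\sL(\Gamma))$ have the same coefficients. The moments of $a^*a$ for the functional with density $1\otimes h$ are those of $a_\Gamma^*a_\Gamma$ for the trace. Hence
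\[
\norm{a(1\otimes y)}_p^p=\norm{a(1\otimes\lvert y^*\rvert)}_p^p=\tr\bigl(\lvert a\rvert^p(1\otimes h)\bigr)=\norm{a_\Gamma}_p^p.
\]
By \eqref{eq:eigen}, the isometry $a_\Gamma\mapsto a(1\otimes y)$ intertwines the $n$-th amplifications of $T_{m|_\Gamma}$ and $T_m$. This gives both inequalities.
\end{proof}

\subsection{Subgroups with non-amenable closure}
Let $F$ be the free group of rank two, with word length $\lvert\cdot\rvert$. The following lemma is a truncated form of the counterexample to Fourier--Schur transference of \cite{GPPW}, and the martingale argument is theirs. We include a proof for completeness.

\begin{lemma}\label{lemma:free}
The functions $\phi_N(s)=\max(1-\lvert s\rvert/N,0)\,i^{\lvert s\rvert}$ on $F$ satisfy, for every $q\in\mathopen]2,\infty\mathclose[$,
\[
\sup_N\norm{\tilde\phi_N}_{\cbMS^q(F)}<\infty\qquad\text{and}\qquad\sup_N\norm{\phi_N}_{\M^q(F)}=\infty.
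\]
\end{lemma}

\begin{proof}
Let $l(s,t)$ be the length of the longest common final segment of the reduced words $s$ and $t$. For $\lvert\zeta\rvert=1$, we have $\zeta^{\lvert st^{-1}\rvert}=\zeta^{\lvert s\rvert}\zeta^{\lvert t\rvert}\zeta^{-2l(s,t)}$. Let $\varepsilon_n$ be the indicator function of the equivalence relation ``$s=t$ or $l(s,t)\geq n$''. The Schur multipliers with symbols $\varepsilon_n$ form a decreasing sequence of trace-preserving conditional expectations. Outside the diagonal,
\[
\zeta^{-2l}=\sum_{n\geq 0}\zeta^{-2n}(\varepsilon_n-\varepsilon_{n+1}),
\]
and the right-hand side vanishes on the diagonal. Non-commutative martingale transforms are bounded on $L^q$ \cite{PXmart}, so the kernels $\zeta^{\lvert st^{-1}\rvert}$ are uniformly bounded in $\cbMS^q(F)$. Averaging over $\zeta$ against a Fej\'er kernel centred at $i$ gives the first assertion.

For the second, it is enough to show that the pointwise limit $i^{\lvert\cdot\rvert}$ of the $\phi_N$ is not in $\M^q(F)$. Let $\chi_n=\sum_{\lvert s\rvert=n}\lambda(s)$ and $X=\chi_1/(2\sqrt3)$. The relations $\chi_1^2=\chi_2+4$ and $\chi_1\chi_n=\chi_{n+1}+3\chi_{n-1}$, $n\geq 2$, give for $\lvert\zeta\rvert<1$
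\[
Y_\zeta=\sum_{n\geq 0}3^{-n/2}\zeta^n\chi_n=\frac{1-\zeta^2/3}{1-2\zeta X+\zeta^2}.
\]
The series converges in norm by Haagerup's inequality \cite{Haagerup}. By \cite{Kesten}, $X$ is distributed as $\cos\theta$, where $\theta\in[0,\pi]$ has a density comparable to $\sin^2\theta$. For $r=1-\delta$ and $\delta\to 0$, we deduce
\[
\norm{Y_r}_q^q\gtrsim\int_0^\delta\frac{\theta^2\,d\theta}{\delta^{2q}}\gtrsim\delta^{3-2q}
\qquad\text{and}\qquad
\norm{Y_{-ir}}_q^q\lesssim\int_0^\pi\frac{d\theta}{(\delta+\lvert\cos\theta\rvert)^q}\lesssim\delta^{1-q}.
\]
The multiplier with symbol $i^{\lvert\cdot\rvert}$ sends $Y_{-ir}$ to $Y_r$. It is unbounded since $\delta^{2-q}\to\infty$.
\end{proof}

\begin{proposition}\label{proposition:negative}
Let $G$ be an admissible locally compact group containing $F$ as a discrete subgroup. There exists a smooth function $m$ on $G$, vanishing at infinity, such that $m\in\cbM^q(G)$ for every $q\in\mathopen]1,\infty\mathclose[$ and $m|_F\notin\M^q(F)$ for every $q\neq 2$.
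\end{proposition}

\begin{proof}
For $n\geq 1$, let $p_n=2+1/n$ and $q_n=2+n$. Applying Theorem~\ref{theorem:extension} to a suitable multiple of some $\phi_N$, we obtain $m_n\in\sD(G)$ and a finitely supported function $a_n$ on $F$ such that
\[
\norm{m_n}_{\cbM^{q_n}(G)}\leq 2^{-n}\qquad\text{and}\qquad\norm{T_{m_n|_F}\hat a_n}_{L^{p_n}(\widehat F)}>n\norm{\hat a_n}_{L^{p_n}(\widehat F)}.
\]
Let $K_n\subset G$ be the union of the supports of $m_n$ and $a_n$. Both inequalities persist when $m_n$ and $a_n$ are translated by the same element of $F$. As $F$ is not relatively compact, we may thus suppose that the $K_n$ are pairwise disjoint and that each compact set meets only finitely many of them.

The function $m=\sum_nm_n$ is then smooth. By (M1), the series converges uniformly and in every $\cbM^q(G)$, $1<q<\infty$. Since $m=m_n$ on $K_n$, we have $\norm{m|_F}_{\M^{p_n}(F)}>n$ for every $n$. By (M1) again, $m|_F\notin\M^q(F)$ for $q\neq 2$.
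\end{proof}

It remains to find the free group. This is a standard consequence of the theory of Zariski dense subgroups.

\begin{lemma}\label{lemma:schottky}
Let $G$ be a connected Lie group and let $\Gamma$ be a subgroup of $G$ with non-amenable closure. Then $\Gamma$ contains a free group of rank two which is discrete in $G$.
\end{lemma}

\begin{proof}
Let $\rho$ be the adjoint representation of $G$ on the quotient of its Lie algebra by the radical. The kernel of $\rho$ is solvable and its image is closed. Let $L$ be the real Zariski closure of $\rho(\Gamma)$. If the Lie group $L$ were amenable, so would be $\rho^{-1}(L)$ and its closed subgroup $\overline\Gamma$. Hence the identity component $L^0$, which has finite index in $L$, has a quotient $L'$ which is simple, non-compact and centre-free.

The image of $\Gamma\cap\rho^{-1}(L^0)$ in $L'$ is Zariski dense. Every Zariski dense subgroup of $L'$ contains a Schottky subgroup \cite[\S\,4]{Benoist}, and in particular two elements which freely generate a discrete subgroup. Any lifts of these two elements to $\Gamma$ freely generate a discrete subgroup of $G$.
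\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Part (i) is a special case of Proposition~\ref{proposition:positive}. For (ii), take $F\subset\Gamma$ from Lemma~\ref{lemma:schottky} and $m$ from Proposition~\ref{proposition:negative}. Since $L^q(\widehat F)$ is a subspace of $L^q(\widehat\Gamma)$, the relation $m|_F\notin\M^q(F)$ implies $m|_\Gamma\notin\M^q(\Gamma)$.
\end{proof}

\subsection{Pullbacks by quotient homomorphisms}
The pullback of a symbol by a quotient homomorphism need not be a symbol \cite[\S\,7]{CPPR}, but the counterexample given there uses multipliers which are not completely bounded. For completely bounded multipliers, the pullback theorem does hold for open homomorphisms with amenable domain \cite[\S\,4.2]{Poissel}. We end by showing that it fails without amenability.

\begin{proposition}
Let $\ell$ be a prime number and let $G=\SL_2(\mathbf{Q}_\ell)$. There exist a locally compact group $H$, an open surjective continuous homomorphism $\pi$ from $H$ to $G$ with discrete abelian kernel, and a locally constant function $m$ on $G$ such that, for every $q\in\mathopen]1,\infty\mathclose[$ with $q\neq 2$,
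\[
m\in\cbM^q(G)\qquad\text{and}\qquad m\circ\pi\notin\M^q(H).
\]
\end{proposition}

\begin{proof}
The group $G$ is admissible and unimodular. Two suitable hyperbolic automorphisms $s_1,s_2$ of its tree generate a discrete free subgroup $F$. Let $m$ be given by Proposition~\ref{proposition:negative}; here smooth means locally constant.

Let $(K_n)$ be a basis of neighbourhoods of $e_G$ made of compact open subgroups, and let
\[
I=\bigsqcup_n(G/K_n)\times\mathbf{N},\qquad N=\bigoplus_I\mathbf{Z}/2\mathbf{Z},\qquad H=N\rtimes G.
\]
The group $H$ is unimodular. We denote by $\tau$ its Plancherel trace and by $\pi$ its projection onto $G$. It is sufficient to prove that $\norm{m|_F}_{\M^p(F)}\leq\norm{m\circ\pi}_{\M^p(H)}$.

Almost every point of $\widehat N=\{\pm1\}^I$ assigns distinct sequences of signs to the cosets in each $G/K_n$. So $G$ acts essentially freely on $\widehat N$. If $K$ is a compact open subgroup of $G$, the measured $K$-space $\widehat N$ is thus a product $K\times Y$, and
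\[
\sL(N\rtimes K)\simeq B(L^2(K))\mathbin{\overline\otimes}L^\infty(Y).
\]
For an open subgroup $L$ of $K$, let $e_L\in\sL(H)$ be the average of $\lambda$ over $L$. It is a projection of finite trace, and the above isomorphism sends it to a projection of rank $[K:L]$ tensored with $1$.

Take $L=K\cap s_1^{-1}Ks_1\cap s_2^{-1}Ks_2$. By unimodularity, $L$ and $s_jLs_j^{-1}$ have the same index in $K$. There are therefore $v_j\in\sL(N\rtimes K)$ such that
\[
v_j^*v_j=\lambda(s_j)e_L\lambda(s_j)^*\qquad\text{and}\qquad v_jv_j^*=e_L.
\]
Setting $\rho_K(s_j)=v_j\lambda(s_j)$ defines a homomorphism $\rho_K$ from $F$ to the unitary group of $e_L\sL(H)e_L$.

Fix $s\in F$. Choose a compact open subgroup $K'$ such that $K'\cap F=\{e_G\}$ and $m$ is constant on $K's$. For all small enough $K$, we have $\rho_K(s)\in\sL(N\rtimes K')\lambda(s)$. Then $\rho_K(s)$ is the Fourier transform of an element of $A(H)\cap L^2(H)$ supported in $\pi^{-1}(K's)$. Hence
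\[
T_{m\circ\pi}(\rho_K(s))=m(s)\rho_K(s),\qquad\text{and}\qquad\tau(\rho_K(s))=0\ \text{ if }s\neq e_G.
\]
Let $a$ be a finitely supported function on $F$. The operators $\rho_K(a)=\sum_sa(s)\rho_K(s)$ are uniformly bounded. By the second relation, their $*$-moments for the normalised trace converge to those of $\hat a$ as $K$ shrinks, so
\[
\tau(e_L)^{-1/p}\norm{\rho_K(a)}_{L^p(\widehat H)}\longrightarrow\norm{\hat a}_{L^p(\widehat F)}.
\]
Applying this to $a$ and to $(m|_F)a$, and using the first relation, we obtain the desired inequality.
\end{proof}

\end{document}
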